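\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\ga}{\mathfrak a}\newcommand{\gb}{\mathfrak b}
\newcommand{\gc}{\mathfrak c}\newcommand{\gf}{\mathfrak f}
\newcommand{\gm}{\mathfrak m}\newcommand{\gp}{\mathfrak p}
\newcommand{\gs}{\mathfrak s}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\del}{\partial}\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
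\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Fitt}{Fitt}\DeclareMathOperator{\divis}{div}

\begin{document}
\title{Good formal structures for flat meromorphic connections
along foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a flat meromorphic connection along an arbitrary foliation, on a
quasi-excellent scheme of characteristic zero, acquires good formal structures
after blowing up. This removes the nondegeneracy hypothesis from Kedlaya's
theorem on resolution of turning points. The foliation may be singular and need
not have first integrals. Connections depending meromorphically on parameters
are a special case. The proof treats one derivation at a time, using cyclic
vectors and a principalization procedure that respects a flag of foliations.
\end{abstract}

\section*{Introduction}

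By the theorem of Hukuhara, Levelt and Turrittin, a linear differential system
over a field of formal Laurent series becomes, after ramification, a direct sum
of regular systems twisted by exponentials. In several variables such a
decomposition can fail at certain points of the polar divisor, the
\emph{turning points}. Sabbah \cite{sabbah} conjectured that on a surface they
can be removed by blowing up. This was proved by Mochizuki \cite{M1,M2} for
algebraic varieties of any dimension, and by Kedlaya \cite{K1},
\cite[Theorem~8.1.3]{K2} for nondegenerate differential schemes. Kedlaya later
gave a functorial construction \cite{K3}. Recently Mochizuki \cite{M3} showed
that, on a projective variety, the connections of bounded rank and irregularity
can be resolved in a bounded family.

In these theorems the connection differentiates in every direction:
\emph{nondegeneracy} requires derivations dual to a regular system of
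parameters at each point. This excludes the equations for which turning points
were first studied, the systems $\epsilon\,\del u/\del x=A(x,\epsilon)u$, in
which there is no derivation with respect to $\epsilon$. (For one variable and
one parameter, see Iwano and Sibuya \cite{IS}.) It also excludes connections
that exist only along the leaves of a foliation.

In this paper we drop the hypothesis. Let $X$ be any integral separated
noetherian quasi-excellent $\QQ$-scheme, and let $\cD$ be any coherent sheaf of
derivations on $X$ closed under brackets. Our main result
(Theorem~\ref{T:main}) is that every flat meromorphic $\cD$-connection has a
good formal structure everywhere on some regular projective modification of
$X$. That is, after ramification it splits formally at each point as
\[
\bigoplus_\alpha E(\omega_\alpha)\otimes V_\alpha .
\]
Here the $V_\alpha$ have free lattices with logarithmic poles, and the
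$\omega_\alpha$ are closed $1$-forms along the foliation. Each $\omega_\alpha$,
and each difference $\omega_\alpha-\omega_\beta$, is either logarithmic or a
nonvanishing logarithmic form divided by a monomial.

The argument has three parts, which we now describe.

\subsection{Birational geometry}

The first part (\S\ref{S:flag}--\ref{S:models}) constructs modifications on
which the foliation carries a complete flag $\cG_1\subset\dots\subset\cG_n$ of
involutive subbundles. On such a modification, an ideal stable under $\cG_i$
can be made principal without changing $\cG_i$.

The method of weighted centers comes from Abramovich, Temkin and
W{\l}odarczyk \cite{ATW,W}. Together with Belotto da Silva they adapted it to
a single foliation on a smooth variety \cite{ABTW}, extending earlier work
\cite{Bel}. The idea of making a generically transverse subvariety transverse
is also taken from \cite{ABTW}. We need flags, singular ambient schemes, and an
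output that is a scheme rather than a stack, so we give the proofs.

\subsection{Local structure theory}

The second part (\S\ref{S:local}) is a criterion for the existence of a
decomposition. For each $i$, choose a derivation generating $\cG_i/\cG_{i-1}$
and a cyclic vector for it. The criterion asks that each coefficient of the
resulting scalar equation generate a monomial ideal \emph{once it is
differentiated along $\cG_{i-1}$}. The use of spectral radii and of the
endomorphism module follows \cite{K1}. Newton polygons along the fibres of a
fibration were used by Andr\'e \cite{andre}, and the lattices we use are those
of G\'erard and Levelt \cite{GL}.

\subsection{Global results}

In the third part (\S\ref{S:global}) we meet the criterion in $n$ rounds of
principalization. The $i$-th round involves only $\cG_{i-1}$-stable ideals, so
it does not undo the earlier rounds. A last principalization makes the lattices
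free. We use neither the Kedlaya--Mochizuki theorem nor the Berkovich discs and
harmonic metrics that enter its proofs. Remark~\ref{R:recover} explains how to
recover \cite[Theorem~8.1.3]{K2}.

\subsection{Further remarks}

Two refinements are not proved here. First, our modification depends on choices
and may alter $X$ away from the polar locus; we do not obtain the functoriality
of \cite{K3}. Second, on the modification we use the logarithmic derivations
that are linear combinations of sections of $\cD$. For nondegenerate schemes,
smooth families, and more generally log smooth foliations, these are all the
logarithmic derivations tangent to the foliation (Corollary~\ref{C:smooth}).
For a singular foliation there may be more, and we do not know whether the
theorem holds for the larger sheaf.

\section{Differential schemes}

\subsection{Good formal structures}

\begin{hypothesis}\label{H:main}
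Let $X$ be an integral separated noetherian quasi-excellent $\QQ$-scheme with
function field $K$. Let $\cD$ be a coherent $\cO_X$-module of derivations of
$\cO_X$, closed under brackets. Put $F=\cD\otimes K$ and $n=\dim_KF$. Let
$Z\neq X$ be a closed subset. Let $\cE$ be a vector bundle on $X\setminus Z$
with a flat $\cD$-connection, that is, an action of $\cD$ that is
$\cO$-linear in the derivation, satisfies the Leibniz rule, and respects
brackets.
\end{hypothesis}

\begin{defn}
A \emph{modification} $f:Y\to X$ is a projective birational morphism with $Y$
integral. Write $\cD\cO_Y$ for the $\cO_Y$-submodule of $F$ generated by $\cD$.
Suppose that $Y$ is regular and that $W=f^{-1}(Z)$ is a strict normal crossings
divisor. Define
\[
\cD_Y=\{\delta\in\cD\cO_Y:\ \delta\text{ preserves $\cO_Y$ and the ideal of }W\}.
\]
This is a coherent sheaf, closed under brackets, and it acts on $f^*\cE$.
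\end{defn}

\begin{defn}\label{D:good}
With $(Y,W)$ as above, let $t_1,\dots,t_m$ be equations of the components of
$W$ through a point $y$. A \emph{ramified completion} at $y$ is a ring
$R=R_0[x_1,\dots,x_m]$, where $R_0$ is a finite \'etale local extension of
$\widehat\cO_{Y,y}$ and $x_l=t_l^{1/h}$ for some $h\geq1$. It is a complete
regular local ring on which $\cD_Y$ acts. Put $S=R[(x_1\cdots x_m)^{-1}]$. A
\emph{lattice} in a finite projective $S$-module is a finite $R$-submodule that
spans it over $S$.

A \emph{closed form} is a linear map $\omega:\cD_{Y,y}\to S$ satisfying
$\delta\omega(\delta')-\delta'\omega(\delta)=\omega([\delta,\delta'])$. It
defines a connection $E(\omega)=S\be$ by $\delta\be=\omega(\delta)\be$. Its
\emph{polar ideal} is the fractional ideal
$\gb(\omega)=R+\sum_\delta R\,\omega(\delta)$.

We say that $f^*\cE$ has a \emph{good formal structure} at $y$ if, for some
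ramified completion, there is an isomorphism of connections
\[
f^*\cE\otimes S\cong\bigoplus_\alpha E(\omega_\alpha)\otimes_SV_\alpha
\]
with the following properties.
\begin{enumerate}
\item[(a)] Each $V_\alpha$ has a free lattice stable under $\cD_Y$.
\item[(b)] The ideals $\gb(\omega_\alpha)$ and
$\gb(\omega_\alpha-\omega_\beta)$ are each generated by the inverse of a
monomial in $x_1,\dots,x_m$, and together they are totally ordered by
inclusion.
\end{enumerate}
\end{defn}

Closed forms have to replace the functions used in \cite{K2}. For example, the
equation $x\,\del u/\del x=u/\epsilon$ has solution $x^{1/\epsilon}$, and the
form $dx/(\epsilon x)$ has no meromorphic primitive, even up to a logarithmic
form.

\begin{theorem}\label{T:main}
Under Hypothesis~\ref{H:main}, there is a modification $f:Y\to X$ such that $Y$
is regular, $f^{-1}(Z)$ is a strict normal crossings divisor, and $f^*\cE$ has
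a good formal structure at every point of $Y$.
\end{theorem}

\subsection{Stable ideals}

An ideal is \emph{stable} under a set of derivations if they map it into
itself. We use the following standard facts about noetherian $\QQ$-algebras.
\begin{itemize}
\item The minimal primes of a stable ideal are stable.
\item A derivation lifts to the blowup of an ideal stable under it.
\item If a derivation acts on a finite module, the Fitting ideals of the module
are stable.
\item A finite module of rank $\rho$ over a domain is locally free modulo
torsion if $\Fitt_\rho$ is invertible.
\end{itemize}

\begin{lemma}\label{L:temkin}
Let $Y$ be a modification of $X$ and let $I\neq0$ be an ideal on $Y$. There is
a modification $Y'\to Y$ such that $Y'$ is regular, $I\cO_{Y'}$ defines a
divisor with strict normal crossings support, and every derivation preserving
$I$ lifts to $Y'$.
\end{lemma}
\begin{proof}
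By \cite[Theorem~1.1.11]{T}, for any ideal on a noetherian quasi-excellent
$\QQ$-scheme there is a sequence of blowups with the first two properties,
functorial for regular morphisms. It suffices to show that its successive
centers are stable under a derivation $\delta$ preserving $I$. This can be
checked over a completed local ring $A$ of $Y$. The map $A\to A[[t]]$ is
regular, and $\exp(t\delta)$ is an automorphism of $A[[t]]$ preserving
$IA[[t]]$. So it preserves the sequence of centers. Now reduce modulo $t^2$.
\end{proof}

\section{Principalization along a flag}\label{S:flag}

In this section $P$ is any noetherian $\QQ$-scheme, possibly nonreduced.

\subsection{Canonical centers}

\begin{defn}
A \emph{flag} on $P$ is a locally free Lie algebroid $\cG$ of finite rank $r$,
whose action on $\cO_P$ need not be faithful, together with subbundles
$0=\cG_0\subseteq\cG_1\subseteq\dots\subseteq\cG_\ell=\cG$ closed under
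brackets, where $\ell\geq1$. An ordered local basis is \emph{adapted} if each
$\cG_i$ is spanned by an initial segment. The \emph{level} of a member of the
basis is the least $i$ such that it lies in $\cG_i$. A morphism $P'\to P$ of
noetherian schemes is \emph{equivariant} if it comes with a compatible action
of $\cG$ on $P'$. The flag then pulls back to $P'$.
\end{defn}

\begin{defn}
A \emph{filtration} is a family of ideals $I=(I_t)_{t\in\QQ}$ that is locally
generated by finitely many sections $f_j$ placed in degrees $t_j>0$. This means
that $I_t$ is generated by the products of the $f_j$ of total degree at least
$t$; thus $I_t=\cO_P$ for $t\leq0$. Write $V(I)$ for the common zero locus of
the $f_j$. We identify an ideal with the filtration that it generates in
degree~$1$.

The \emph{order} of a function $f$ at $p$ along $\cG_i$ is the least $k$ such
that $\theta_1\cdots\theta_kf$ is a unit at $p$ for some
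$\theta_1,\dots,\theta_k\in\cG_i$. The order of $I$ is the minimum of
$(\text{order of }f_j)/t_j$. It does not depend on the generators, and it is
upper semicontinuous in $p$. Let $\bar I$ be the smallest $\cG_1$-stable
filtration containing $I$. It is generated in the same degrees as $I$, and
$V(\bar I)$ is the locus where $I$ has infinite order along $\cG_1$.
\end{defn}

\begin{defn}\label{D:center}
Let $J$ be a filtration and let $p\in V(J)$. We say that $\theta\in\cG$ has
\emph{weight at most $w$} if $\theta J_t\subseteq J_{t-w}$ for all $t$. Let
$\mathbf w=(w_1,\dots,w_r)$ be nonnegative rational numbers, nonincreasing
within each level. We call $J$ a \emph{center of type $\mathbf w$} at $p$ if
there is an adapted basis $\delta_1,\dots,\delta_r$ near $p$ such that:
\begin{enumerate}
\item[(a)] $\delta_i$ has weight at most $w_i$;
\item[(b)] for each $u>0$, the map $g\mapsto(\delta_ig(p))_{i:\,w_i=u}$ from
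$J_{u,p}$ to $\kappa(p)^{\{i:\,w_i=u\}}$ is surjective.
\end{enumerate}
Types are ordered lexicographically.
\end{defn}

If $g\in J_u$ and $w_i<u$, then $\delta_ig(p)=0$. So by (b) and block
triangularity, there are $y_j\in J_{w_j}$, indexed by the $j$ with $w_j>0$,
such that
\begin{equation}\label{E:det}
\det(\delta_iy_j)_{w_i,w_j>0}\ \text{ is a unit at }p .
\end{equation}
Also, if $I\subseteq J$ and the weights of level $1$ are at most $w$, then $I$
has order at least $1/w$ along $\cG_1$ at $p$.

\begin{prop}\label{P:center}
Let $I$ be a filtration and let $p\in V(I)$. Among the types of centers at $p$
containing $I$ there is a least one, $\mathbf w(I,p)$. Among the centers of
that type containing $I$ there is a smallest germ, $J(I,p)$. They have the
following properties.
\begin{enumerate}
\item[(a)] They commute with equivariant base change.
\item[(b)] The germ $J(I,p)$ extends to a filtration $J$ near $p$ such that
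$\mathbf w(I,p')=\mathbf w(I,p)$ and $J(I,p')=J_{p'}$ for $p'\in V(J)$, while
$\mathbf w(I,p')>\mathbf w(I,p)$ for $p'\in V(I)\setminus V(J)$.
\item[(c)] If $I$ is $\cG_{i-1}$-stable, then the weights of level less than
$i$ vanish, and the largest weight of level $i$ is the reciprocal of the order
of $I$ along $\cG_i$.
\end{enumerate}
\end{prop}
\begin{proof}
We induct on $r+\ell$. Let $a$ be the order of $I$ at $p$ along $\cG_1$.

\emph{Case 1: $a=\infty$.} If $\ell=1$, take $\mathbf w=0$ and $J=\bar I$.
Otherwise, delete $\cG_1$ from the flag, and let $J$ be the center attached to
$\bar I$ for the shorter flag. For $\theta\in\cG_1$, the automorphism
$1+\varepsilon\theta$ of $P[\varepsilon]/(\varepsilon^2)$ acts on the flag by
$1+\varepsilon[\theta,\cdot]$ and preserves $\bar I$. By (a) for the shorter
flag, it preserves $J$. Hence $J$ is $\cG_1$-stable. In particular
$\theta y_j(p)=0$ for all $j$. By \eqref{E:det}, the fibre of $\cG_1$ at $p$
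lies in the span of the basis vectors of weight $0$ in $\cG_2$. Exchanging some
of these for a basis of $\cG_1$ shows that $J$ is a center for the original
flag, with weights $0$ in level $1$.

Conversely, a center containing $I$ with weights $0$ in level $1$ is
$\cG_1$-stable. So it contains $\bar I$, and it is a center for the shorter
flag. Passing between the two flags only moves these zeros within the type, and
this preserves the ordering. Thus $J$ is the required center. Points of
$V(I)\setminus V(\bar I)$ have finite order and hence positive first weight.
So (a)--(c) follow from the induction hypothesis.

\emph{Case 2: $a<\infty$.} Put $w=1/a$. Choose $f\in I_t$ of order $k=at$, and
$\theta_1,\dots,\theta_k\in\cG_1$ with $\theta_1\cdots\theta_kf$ a unit. Put
\[
y=\theta_2\cdots\theta_kf,\qquad \del=\theta_1/\theta_1(y),\qquad H=V(y).
\]
Then $p\in H$ and $\del y=1$. The sections of $\cG$ that kill $y$ restrict to a
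flag $\cG^H$ on $H$ of rank $r-1$. Let $I^H$ be the filtration on $H$ generated
by the $\del^if_j|_H$ in the degrees $t_j-iw$, whenever these are positive. It
has order at least $a$ at $p$ along $\cG^H_1$.

Define the \emph{extension} of a filtration $J^H$ on $H$ by
\[
J_u=\{g:\ \del^ig|_H\in J^H_{u-iw}\text{ for all }i\geq0\}.
\]
Then $I\subseteq J$ if and only if $I^H\subseteq J^H$. Taylor's formula
$g\mapsto\sum_i(-y)^i\del^ig/i!$ identifies the $y$-adic completion of $\cO_P$
with $\cO_H[[y]]$, and there $J_u$ becomes $\sum_iy^iJ^H_{u-iw}$. The same
formula, with $[\del,\cdot]$ in place of $\del$, lifts a section of $\cG^H_j$
to a formal section of $\cG_j$ that acts coefficientwise. Approximating these
lifts modulo a high power of $y$, we see that $J$ is a filtration. We also see
that if $J^H$ is a center of type $\mathbf w^H$, with weights at most $w$ in
level $1$, then $J$ is a center of type $(w,\mathbf w^H)$. By (c) on $H$, this
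applies to $J^H=J(I^H,p)$. We claim that its extension is the required center.

Let $J'\supseteq I$ be a center of type $\mathbf w'$. Then $w_1'\geq w$, so we
may assume $w'_1=w$. All of $\cG_1$ then has weight at most $w$ for $J'$, and
so $y\in J'_w$. It follows by induction on the degree that $J'$ is the
extension of $J'|_H$. Indeed, if $g$ lies in degree $u$ of the extension, we
may subtract an element of $J'_u$ and divide by $y$ to land in degree $u-w$.

Express $\del$ in an adapted basis $\delta_i$ for $J'$. Since $\del y=1$, some
basis vector of level $1$ and weight $w$ has a unit coefficient, so we may take
$\delta_1=\del$. For $i>1$, replace $\delta_i$ by $\delta_i-\delta_i(y)\del$.
As $\delta_i(y)\in J'_{w-w'_i}$, this preserves both conditions of
Definition~\ref{D:center}. Restricting to $H$ shows that $J'|_H$ is a center of
type $(w'_2,\dots,w'_r)$ containing $I^H$. The claim follows by induction.

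Each step of the construction commutes with equivariant base change, which
gives (a). Assertion (c) is clear. For (b), the order is at most $a$ near $p$.
Where it is less than $a$, the first weight exceeds $w$. Where it equals $a$,
the same $y$ and $\del$ may be used, and we apply (b) on $H$. The second
alternative holds along $V(J)$, because $J$ remains a center of the same type
at the nearby points of $V(J)$.
\end{proof}

If $V(I)\neq\emptyset$, then by (b) the type attains a minimum on a closed
subset of $V(I)$. The germs $J(I,p)$ along this subset glue to a filtration
$J$ on $P$, which is trivial elsewhere. We call it the \emph{canonical center}
of $I$. By (a), it is also defined on noetherian Deligne--Mumford stacks.

\subsection{Weighted blowups}

Let $J$ be the canonical center of $I$. Choose $q\geq1$ such that its weights,
and the degrees of generators of $I$ and $J$, lie in $\frac1q\ZZ$. Put
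\[
B=\Spec_P\bigoplus_{t\in\frac1q\ZZ}J_ts^{-qt}.
\]
The \emph{vertex} of $B$ is the common zero locus of the summands with $t>0$.
Let $B_+$ be its complement. The \emph{weighted blowup} is
$P'=[B_+/\mathbb G_m]$, the stack-theoretic Proj of
$\bigoplus_{t\geq0}J_t$ (see \cite{ATW,W}). It is a Deligne--Mumford stack,
proper over $P$, and isomorphic to $P$ away from $V(J)$. The equation $s=0$
defines its exceptional Cartier divisor. The \emph{transform} $I'$ is generated
by the $f_js^{-qt_j}$ in the degrees $t_j$. If $I$ is an ideal, then
$I\cO_B=s^qI'$.

Let $\cG$ act on $\cO_P[s^{\pm1}]$ by killing $s$. Let $\cG_B$ consist of the
sections of $\cG\otimes\cO_B$ that preserve $\cO_B$.

\begin{lemma}\label{L:transform}
Near a point of $V(J)$, the sheaf $\cG_B$ is free on the
$\delta_i'=s^{qw_i}\delta_i$. It descends to a flag $\cG'$ on $P'$, and
$B_+\to P'$ is equivariant. The dual of $\cG'$ is locally generated by
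$\cG^\vee$, the differentials of functions on $P'$, and $de/e$, where $e$ is an
equation of the exceptional divisor.
\end{lemma}
\begin{proof}
The $\delta_i'$ preserve $\cO_B$. Put $y_j'=y_js^{-qw_j}$. The determinant of
$(\delta_i'y_j')$ equals the determinant in \eqref{E:det}, so it is a unit.
Write a section of $\cG_B$ as $\sum c_i\delta_i'$ with $c_i\in\cO_B[s^{-1}]$.
The $c_i$ with $w_i=0$ lie in $\cO_B$. Applying the section to the $y_j'$ shows
that the others do too. So the $\delta'_i$ form a basis, and $\cG_B^\vee$ is
generated by $\cG^\vee$ and the $dy'_j$.

The sheaf $\cG_B$ is graded and closed under brackets, so it descends. Locally
on $P'$ we have $\cO_{B_+}=\cO_{P'}[\tau^{\pm1}]$ with $s=e/\tau$. As $ds=0$,
we get $d\tau/\tau=de/e$. Each $y_j'$ is a function on $P'$ times a power of
$\tau$, which gives the last assertion.
\end{proof}

\begin{lemma}\label{L:drop}
If $b\in B_+\cap V(I')$ lies over $p\in V(J)$, then
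$\mathbf w(I',b)>\mathbf w(I,p)$.
\end{lemma}
\begin{proof}
We follow the induction in Proposition~\ref{P:center}. In Case~1, the first
step of the flag on $B$ is $\cG_1\otimes\cO_B$, so $\overline{I'}=(\bar I)'$.
If $I'$ has finite order at $b$, its first weight is positive and we are done.
This always happens if $\ell=1$, because then $V((\bar I)')$ is the vertex.
Otherwise apply the induction hypothesis to $\bar I$ and the shorter flag.

In Case~2, the $\theta_i'=s^{qw}\theta_i$ lie in the first step of $\cG_B$.
With $f'=fs^{-qt}$, we have $\theta'_1\cdots\theta'_kf'=\theta_1\cdots\theta_kf$,
which is a unit. So $I'$ has order at most $a$ at $b$, and we are done if the
order is less than $a$. If it equals $a$, we may run Case~2 on $B$ with
$y'=ys^{-qw}$ and $\del'=s^{qw}\del$. Since $J_u/yJ_{u-w}=J^H_u$, the scheme
$V(y')$ is the scheme $B$ formed from $(H,J^H)$, with the same flag and the
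same vertex. The filtration induced on it by $I'$ is $(I^H)'$. Apply the
induction hypothesis on $H$.
\end{proof}

\begin{prop}\label{P:principalize}
Let $I\neq0$ be an ideal on an integral noetherian Deligne--Mumford stack over
$\QQ$ with a flag. Blow up the canonical center, replace $I$ and the flag by
their transforms, and repeat.
\begin{enumerate}
\item[(a)] The process stops, and $I$ pulls back to a product of exceptional
ideals.
\item[(b)] If $I$ is $\cG_i$-stable, then the final $\cG_i$ is the pullback of
the initial one.
\item[(c)] If in addition $\cL=\cG_{i+1}/\cG_i$ is a line bundle, then it is
replaced by $\gs\cL$, where $\gs$ is a product of exceptional ideals. If $I$
has order $1$ along $\cG_{i+1}$ at each point of $V(I)$, then $\gs$ is the
pullback of $I$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{L:drop} and Proposition~\ref{P:center}(a), the least type
increases strictly at each step. Suppose a filtration is generated in degrees
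from a given finite set. Then its first weight is $0$ or $t/k$, with $t$ in
that set and $k$ a positive integer, and these numbers satisfy the ascending
chain condition. Once the first weight is fixed, $\bar I$ or $I^H$ is again
generated in degrees from a fixed finite set. By induction the types of ideals
satisfy the ascending chain condition. This proves (a).

If $I$ is $\cG_i$-stable, then the weights of level at most $i$ vanish, and
$I'$ is $\cG_i$-stable. So (b) and the first part of (c) follow from
Lemma~\ref{L:transform}. If the order along $\cG_{i+1}$ is $1$, then the weight
of level $i+1$ is $1$. Thus $\cL$ is multiplied by $s^q$ while $I$ is divided
by $s^q$. The order remains $1$ on $V(I')$, since
$(s^q\theta)(fs^{-q})=\theta f$. This proves the rest of (c).
\end{proof}

\section{Models}\label{S:models}

Return to Hypothesis~\ref{H:main}. Since $F$ acts faithfully on $K$, there are
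$z_1,\dots,z_n\in K$ whose differentials form a basis of $F^\vee$. The dual
basis $\del_1,\dots,\del_n$ of $F$ commutes, because its brackets kill every
$z_j$. Put $F^i=K\del_1+\dots+K\del_i$.

The sheaf $\cD$ acts on itself by brackets, so $\Fitt_n(\cD)$ is stable. Let
$X_0$ be its blowup. Then $\cD\cO_{X_0}$ is locally free and acts on
$\cO_{X_0}$.

\subsection{Orbifold models}

\begin{defn}
Let $Y$ be an integral Deligne--Mumford stack, proper over $X_0$ and isomorphic
to it over a dense open set, whose coarse space is a modification of $X_0$. Let
$\Sigma$ be a finite set of effective Cartier divisors on $Y$. Let $\Omega$ be
the sheaf of rational sections of $F^\vee$ generated by
\[
(\cD\cO_Y)^\vee,\qquad dg\quad(g\in\cO_Y),\qquad
de/e\quad(e\text{ an equation of a member of }\Sigma).
\]
We call $(Y,\Sigma)$ an \emph{orbifold model} if the image of $\Omega$ in
$(F^i)^\vee$ is locally free for each $i\leq n$. We call it a \emph{model} if
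moreover $Y$ is a scheme.
\end{defn}

The dual $\cG=\Omega^\vee$ consists of the derivations in $\cD\cO_Y$ that
preserve $\cO_Y$ and each member of $\Sigma$. The subsheaves $\cG_i=\cG\cap F^i$
form a flag with line bundle quotients. Adding a $\cG$-stable divisor to
$\Sigma$ changes nothing.

The coarse space of a weighted blowup is the Proj, over the previous coarse
space, of the direct image of $\bigoplus_{t\geq0}J_t$. So by
Lemma~\ref{L:transform}, blowing up a canonical center and adding the
exceptional divisor to $\Sigma$ turns an orbifold model into another one.

\begin{lemma}\label{L:exists}
Orbifold models exist.
\end{lemma}
\begin{proof}
Let $P=X_0\times(\mathbb P^1)^n$, with coordinates $u_j$ and tangent sheaves
$\mathcal T_j$ on the factors. Give $P$ the flag
\[
\cD\cO_P\ \subset\ \cD\cO_P\oplus\mathcal T_1\ \subset\ \cdots\ \subset\
\cD\cO_P\oplus\mathcal T_1\oplus\dots\oplus\mathcal T_n .
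\]
Let $\Gamma$ be the closure of the graph $u_j=z_j$, with ideal $I$ and generic
point $\gamma$. At $\gamma$, the filtration $I$ is a center with weights $1$ in
level $1$ and weights $0$ in the other levels: use the basis formed by the
$\del_j$ and the $\del/\del u_j+\del_j$. A basis vector of weight less than $1$
for a center containing $I$ must kill $I$ at $\gamma$, which is impossible in
level $1$. So this type is $\mathbf w(I,\gamma)$.

Run Proposition~\ref{P:principalize}, stopping just before the first center
that contains $\gamma$. This center contains the strict transform $Y$ of
$\Gamma$, and its type is $\mathbf w(I,\gamma)$. Hence near each point of $Y$
there are functions $y_1,\dots,y_n$ vanishing on $Y$ whose differentials form a
basis of the dual of the first step of the flag. On $Y$, the common kernel of
the $dy_j$ is a subbundle of rank $n$, and the remaining steps cut out a
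complete flag of subbundles in it.

At $\gamma$ the $y_j$ generate the maximal ideal. So this kernel consists of
the derivations tangent to $Y$, and its flag is generically $(F^i)$. Its dual
is a quotient of the dual of the ambient algebroid. By
Lemma~\ref{L:transform}, that quotient is $\Omega$, where $\Sigma$ consists of
the restrictions of the exceptional divisors.
\end{proof}

\subsection{Returning to schemes}

Let $\pi:Y\to\bar Y$ be the coarse space of an orbifold model. \'Etale locally
on $\bar Y$, near a geometric point $p$, we have $Y=[\Spec A/\mu]$, where $\mu$
is the finite stabilizer of $p$ \cite[Lemma~2.2.3]{AV}. If all stabilizers act
trivially on the fibres of a vector bundle, then its direct image is a vector
bundle that pulls back to it \cite[Theorem~10.3]{alper}.

Near $p$ we may choose the equations $e$ of the members of $\Sigma$ to be
eigenvectors for $\mu$. Thus $\Omega$ is generated by $\mu$-invariant forms
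together with the $dg$.

\begin{lemma}\label{L:destack}
Suppose the stabilizers of an orbifold model act trivially on $\cG_i$. Then
there is a sequence of blowups of canonical centers, leaving $\cG_i$ unchanged,
after which they act trivially on $\cG$. The coarse space of the result is a
model, and its flag pulls back to the flag on the stack.
\end{lemma}
\begin{proof}
For the first assertion it suffices to pass from $i$ to $i+1$. Put
$\cL=\cG_{i+1}/\cG_i$, and write the image of $\pi^*\pi_*\cL\to\cL$ as
$\ga\cL$. The sheaf $\cG_i$ acts on $\cL$ by brackets. It is generated by
$\pi_*\cG_i$, which preserves $\pi_*\cL$. Hence $\ga$ is $\cG_i$-stable.

Let $p\in V(\ga)$. Then $\mu$ acts on the fibre of $\cL$ through a nontrivial
character $\chi$. Choose a $\chi$-eigenvector $\delta\in\cG_{i+1}$ that
generates $\cL$. Some generator of $\Omega$ takes a unit value on $\delta$. It
is not an invariant one, since a function of character $\chi$ vanishes at $p$.
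So $\delta g$ is a unit for some function $g$. Averaging, we may take $g$ to
have character $\chi^{-1}$. Then $g\delta$ is invariant, so $g\in\ga$. Thus
$\ga$ has order $1$ along $\cG_{i+1}$ at $p$.

Apply Proposition~\ref{P:principalize} to $\ga$. This leaves $\cG_i$ unchanged
and replaces $\cL$ by the pullback of $\ga$ times $\cL$. The new line bundle is
generated by sections of $\pi_*\cL$, so the stabilizers act trivially on it.
They then act trivially on $\cG_{i+1}$, since we are in characteristic zero.

Now suppose the stabilizers act trivially on $\cG$. Then $\Omega$ and its
quotients descend to $\bar Y$, and so do positive multiples of the members of
$\Sigma$. Averaging a generator of $\Omega$ does not change its image in the
fibre at $p$, and the average of $dg$ is the differential of an invariant
function. So $\pi_*\Omega$ is the sheaf $\Omega$ formed on $\bar Y$.
\end{proof}

\begin{prop}\label{P:model}
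Models exist. Moreover, let $Y$ be a model, let $0\leq i<n$, and let $I\neq0$
be a $\cG_i$-stable ideal on $Y$. Then there is a model $(Y',\Sigma')$ over
$Y$, with $\cG'\subseteq\cG\cO_{Y'}$, such that:
\begin{enumerate}
\item[(a)] $\cG'_i=\cG_i\cO_{Y'}$;
\item[(b)] $\cG'_{i+1}/\cG'_i=\gs\cdot(\cG_{i+1}/\cG_i)$ for an invertible
ideal $\gs$;
\item[(c)] $I\cO_{Y'}$ is invertible, and $\Sigma'$ contains its divisor, the
divisor of $\gs$, and the pullbacks of the members of $\Sigma$.
\end{enumerate}
\end{prop}
\begin{proof}
For existence, combine Lemma~\ref{L:exists} with Lemma~\ref{L:destack} for
$i=0$. For the rest, apply Proposition~\ref{P:principalize} to $I$ and then
Lemma~\ref{L:destack}. On the resulting stack, $I$ is locally generated by one
of its sections. The ratios of the other sections to this one are invariant
functions, so $I$ is invertible on the coarse space. The divisors listed in (c)
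are stable on the stack, hence on the coarse space, so they may be added to
$\Sigma'$.
\end{proof}

\section{Local structure theory}\label{S:local}

\subsection{Spectral radii}

Let $k$ be a complete nonarchimedean field of residue characteristic $0$. Let
$\del\neq0$ be a derivation of $k$ of operator norm at most $C$. For a nonzero
finite differential module $V$ over $k$, put
\[
\lambda(V)=\max\{C,\ \text{spectral radius of $\del$ on }V\}.
\]
Such a module has a cyclic vector $\be$, which satisfies a relation
$\sum_{j=0}^da_j\del^j\be=0$ with $d=\dim V$ and $a_d\neq0$. We use the theorem
of Christol and Dwork \cite[Theorem~6.5.3, Corollary~6.5.4]{Kbook}: the
spectral radii greater than $C$ of the Jordan--H\"older factors of $V$ are
exactly the absolute values greater than $C$ of the roots of $\sum a_jT^j$.

\begin{lemma}\label{L:spectral}
\begin{enumerate}
\item[(a)] We have $\lambda(V)=\max\{C,\ \max_{j<d}|a_j/a_d|^{1/(d-j)}\}$.
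There is a norm on $V$ for which $\del$ has operator norm at most $\lambda(V)$.
\item[(b)] For a nonzero direct summand $V'$ of $V$, the number $\lambda(V')$
is $C$ or $|a_j/a_{j'}|^{1/(j'-j)}$ for some $j<j'$ with $a_ja_{j'}\neq0$.
\item[(c)] For $u\in k^\times$, replacing $(\del,C)$ by $(u\del,|u|C)$
multiplies $\lambda(V)$ by $|u|$.
\item[(d)] If $\det V$ is trivial, then $\lambda(\End V)=\lambda(V)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The formula in (a), and (b), restate the theorem just quoted. For the norm,
declare the $\del^j\be$ with $j<d$ to be orthogonal of length $\lambda(V)^j$.
Part (c) follows from the existence of this norm, applied in both directions.

For (d), the induced norm on $\End V$ gives $\lambda(\End V)\leq\lambda(V)$.
Suppose $\lambda(V)>C$. Adjoin to $k$ a constant $u$ with Gauss norm
$|u|=\lambda(V)^{-1}$. This preserves $\lambda(V)$ and does not increase
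$\lambda(\End V)$. By (c) we may assume $\lambda(V)=1>C$. Then $\del$ preserves
the lattice spanned by the $\del^j\be$. It acts on the reduction by a companion
matrix that is not nilpotent. Write $\be\wedge\dots\wedge\del^{d-1}\be$ as $g$
times a horizontal vector. The trace of the matrix is the reduction of
$\del g/g$, which is zero. So the matrix has two distinct eigenvalues, and its
adjoint action is not nilpotent. Hence $\lambda(\End V)=1$.
\end{proof}

\subsection{Splitting lattices}

\begin{lemma}\label{L:split}
Let $(R,\gm)$ be a complete noetherian local $\QQ$-algebra. Let $\del$ be a
derivation with $\del R\subseteq\gm$ that is nilpotent on each $R/\gm^j$. Let
$L$ be a finite $R$-module with an additive operator $T$ such that
$T(gv)=\del(g)v+gT(v)$. Then $L=L^0\oplus L^1$, where the summands are
$T$-stable submodules, $T$ is nilpotent on $L^0/\gm L^0$, and $T$ is bijective
on $L^1/\gm L^1$. Any $R$-linear map commuting with such operators respects the
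decompositions.
\end{lemma}
\begin{proof}
The operator $T$ is linear on each finite-dimensional space
$\gm^jL/\gm^{j+1}L$. So the $\QQ[T]$-module $L/\gm^jL$ is a finite extension of
modules on which $T$ is nilpotent or bijective. There are no nonzero maps or
extensions between these two kinds of module. Hence $L/\gm^jL$ splits
functorially into a nilpotent part and a bijective part. Tensoring either part
with $R/\gm^j$, on which $\del$ is nilpotent, does not change its kind. So both
parts are $R$-submodules. Pass to the limit over $j$.
\end{proof}

\subsection{A criterion for decomposition}

\begin{hypothesis}\label{H:local}
Let $(R,\gm)$ be a complete regular local $\QQ$-algebra. Let
$x_1,\dots,x_{m'}$ be part of a regular system of parameters, let $m\leq m'$,
and put $S=R[(x_1\cdots x_m)^{-1}]$. Let $G$ be a free $R$-module of
derivations, with basis $\delta_1,\dots,\delta_n$, that preserves each ideal
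$(x_l)$. Suppose that each $G_i=R\delta_1+\dots+R\delta_i$ is closed under
brackets.

Let $M$ be a finite projective $S$-module with a flat $G$-connection, and put
$N=\End(M\oplus S)$. Assume the following.
\begin{enumerate}
\item[(a)] For each $i$ there are a monomial $\sigma$ in $x_1,\dots,x_{m'}$ and
a cyclic vector $\be$ for $\sigma^{-1}\delta_i$ on $N\otimes\Frac R$, with
relation $\sum_ja_j(\sigma^{-1}\delta_i)^j\be=0$, with the following property.
Each nonzero $a_j$ equals $\mu_jb_j$, where $\mu_j$ is a monomial in
$x_1,\dots,x_{m'}$ and $b_j\in R$ lies in no proper $G_{i-1}$-stable ideal.
\item[(b)] Let $\cS$ consist of $0$ and, for all $i$, the $\QQ$-divisors
\[
\frac{\divis\mu_{j'}-\divis\mu_j}{j'-j}-\divis\sigma
\qquad(j<j',\ a_ja_{j'}\neq0).
\]
Then $\cS$ is totally ordered, and its members have integer coefficients along
$x_1,\dots,x_m$.
\end{enumerate}
\end{hypothesis}

The hypothesis persists under finite \'etale local extensions of $R$, which we
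make as needed. We use the notation of Definition~\ref{D:good}, with $G$ in
place of $\cD_Y$. A connection is \emph{$G_i$-bounded} if it has a $G_i$-stable
lattice, not necessarily free.

Fix $i$, and let $\gp$ be the largest proper $G_{i-1}$-stable ideal of $R$. It
is prime, it contains every $x_l$, and it contains no $b_j$. For a real
valuation $v$ on $\Frac R$, put $|\cdot|=e^{-v}$. Given a bound $C$ for the
norm of $\delta_i$, write $\lambda_v$ for the invariant $\lambda$ of
$(\delta_i,C)$ over the completion. For the $x_l$-adic valuation we take $C=1$.

\begin{lemma}\label{L:slope}
Let $N'\neq0$ be a direct summand of the connection $N$. There is a monomial
$\hbar$ in $x_1,\dots,x_m$, with $\divis\hbar\in\cS$, such that:
\begin{enumerate}
\item[(a)] $\lambda_v(N')=|\hbar|^{-1}$ for each $x_l$-adic valuation $v$;
\item[(b)] if $\hbar\neq1$, then $\lambda_v(N')=|\hbar|^{-1}>C$ for some
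valuation $v$ centered at $\gp$ and some bound $C\geq1$ for $\delta_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $m'>0$. Extend the $x_l$ to a regular system of parameters of
$R_\gp$. For $\mathbf r\in[0,\infty)^{m'}$ and $\varepsilon\geq0$, let
$v_{\mathbf r,\varepsilon}$ be the monomial valuation with weights $\mathbf r$
on the $x_l$ and weight $\varepsilon$ on the other parameters
\cite[Proposition~3.1]{JM}. Its value on a given element is continuous in
$(\mathbf r,\varepsilon)$, and its valuation ideals are generated by monomials.
Since $\delta_i$ preserves each $(x_l)$, we may take $C=e^\varepsilon$. Put
\[
\phi(\mathbf r,\varepsilon)=\log\lambda_{v_{\mathbf r,\varepsilon}}(N').
\]
By Lemma~\ref{L:spectral}(a), applied to a cyclic vector of $N'$, the function
$\phi$ is continuous. The $b_j$ are units in $R_\gp$. So by
Lemma~\ref{L:spectral}(b,c), the value $\phi(\mathbf r,\varepsilon)$ is either
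$\varepsilon$ or $\langle\mathbf r,\Lambda\rangle$ for some $\Lambda\in\cS$.

Since $\cS$ is totally ordered, its members take distinct values at each
$\mathbf r$ in the open orthant. By connectedness and continuity, there is a
single $\Lambda\in\cS$ with $\phi(\mathbf r,0)=\langle\mathbf r,\Lambda\rangle$
for all $\mathbf r$. It is effective because $\phi\geq0$. For $l>m$, the
localization of $N'$ at $(x_l)$ is a finite $\delta_i$-stable module over
$R_{(x_l)}$, so $\Lambda$ has coefficient $0$ along $x_l$. Write
$\Lambda=\divis\hbar$. This gives (a).

If $\hbar\neq1$, fix $\mathbf r$ in the open orthant. For small
$\varepsilon>0$, continuity forces
$\phi(\mathbf r,\varepsilon)=\langle\mathbf r,\Lambda\rangle>\varepsilon$. This
gives (b).
\end{proof}

\begin{prop}\label{P:decompose}
After a finite \'etale extension of $R$, we have
$M=\bigoplus_\alpha E(\omega_\alpha)\otimes V_\alpha$, where the
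$\omega_\alpha$ are closed forms and the $V_\alpha$ are $G$-bounded.
\end{prop}
\begin{proof}
As $S$ is factorial, any connection of rank $\rho$ over $S$ has determinant
$E(\rho\omega)$ for some closed form $\omega$. Twisting by $E(-\omega)$ makes
the determinant trivial; we call this \emph{normalizing}. It preserves
$G_j$-boundedness. Indeed, the reflexive hull of a $G_j$-stable lattice in
$E(\rho\omega)$ is stable and is generated by a monomial, so
$\omega(G_j)\subseteq R$.

We show by induction on $i$ that $M$ is a direct sum of connections whose
normalizations are $G_i$-bounded. This is trivial for $i=0$. Let $V$ be the
normalization of a summand of $M$, and suppose that it is $G_{i-1}$-bounded.
Direct summands of $V$ are then also $G_{i-1}$-bounded. So, by a second
induction on the rank $\rho$ of $V$, it suffices to show that $V$ is either
$G_i$-bounded or decomposable.

Let $\hbar$ be the monomial given by Lemma~\ref{L:slope} for the summand
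$\End V$ of $N$. By Lemma~\ref{L:spectral}(d), both conclusions of
Lemma~\ref{L:slope} hold for $V$. Put $T=\hbar\delta_i$.

\emph{Step 1: a stable lattice.} Let $L_0$ be a $G_{i-1}$-stable lattice in
$V$, and put $L=\sum_{j\geq0}R\,T^jL_0$. By Lemmas~\ref{L:slope}(a) and
\ref{L:spectral}(a), the module $L$ is bounded for each $x_l$-adic valuation.
Embed $V$ as a summand of a free $S$-module. Then the coordinates of the
elements of $L$ have a common denominator, so $L$ is a lattice. For
$\theta\in G_{i-1}$ we have
\begin{equation}\label{E:bracket}
[\theta,T]=uT+\hbar\theta'\qquad\text{for some }u\in R,\ \theta'\in G_{i-1}.
\end{equation}
By induction on $j$, it follows that $L$ is stable under $G_{i-1}$ as well as
under $T$. If $\hbar=1$, then $V$ is $G_i$-bounded. Assume from now on that
$\hbar\neq1$, so that $\hbar\in\gp$.

\emph{Step 2: $T$ is not nilpotent on $L/\gm L$.} On $\bar L=L/\gp L$ the
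operator $T$ is linear, and \eqref{E:bracket} reads $[\theta,T]=uT$. So
$T^j\bar L$ is stable under $G_{i-1}$. The only stable ideals of $R/\gp$ are
$0$ and $R/\gp$. Applying this to Fitting ideals shows that $\bar L/T^j\bar L$
is free over $R/\gp$, so $T^j\bar L$ is a direct summand of $\bar L$.

If $T^j$ vanished modulo $\gm$, Nakayama's lemma would therefore give
$T^jL\subseteq\gp L$. Take $v$ as in Lemma~\ref{L:slope}(b), and give $V$ the
norm defined by $L$. The elements of $\gp$ have absolute value less than $1$,
and $T$ has norm at most $|\hbar|C<1$ on scalars. So $T^j$ would have norm less
than $1$ on $V$. But $T$ has spectral radius $1$, by
Lemma~\ref{L:spectral}(c).

\emph{Step 3: $T$ has two eigenvalues on $L/\gm L$.} After extending $R$,
choose a unit $c\in R$ whose reduction is an eigenvalue. Suppose that $T-c$ is
nilpotent on $L/\gm L$. Let $\gc\neq0$ be the image of $\bigwedge^\rho L$ in
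$\det V\cong S$. Then $T-\rho c$ is nilpotent on $\gc/\gm\gc$, so $T$ is
bijective there. On the other hand, $T$ acts on $S$ as the derivation
$\hbar\delta_i$. If $\gc\subseteq x^{-1}R$ for a monomial $x$, then
$T^j\gc\subseteq\gc\cap\hbar^jx^{-1}R$. By the Artin--Rees lemma this lies in
$\gm\gc$ for large $j$, a contradiction.

\emph{Step 4: the splitting.} Lemma~\ref{L:split}, applied to $T-c$, gives
$L=L^0\oplus L^1$ with both summands nonzero. Let $V=V^0\oplus V^1$ be the
induced decomposition, with projector $\pi$ onto $V^0$. Then $\pi$ commutes
with $\delta_i$. We must show that it commutes with all of $G$.

The endomorphisms $[\theta,\pi]$, for $\theta\in G$, form a finite $R$-module
$U$. It is stable under $\delta_i$, because flatness gives
$[\delta_i,[\theta,\pi]]=[[\delta_i,\theta],\pi]$. Since $\pi^2=\pi$, the
elements of $U$ interchange $V^0$ and $V^1$. For a suitable monomial $x$,
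evaluation therefore gives maps
\[
U\otimes L^0\to x^{-1}L^1,\qquad U\otimes L^1\to x^{-1}L^0
\]
that commute with $T-c$. Now $T=\hbar\delta_i$ acts as zero on $U/\gm U$ and on
$x^{-1}R/x^{-1}\gm$. So for each map, $T-c$ is nilpotent modulo $\gm$ on one
side and bijective modulo $\gm$ on the other. Both maps vanish by
Lemma~\ref{L:split}. Hence $U=0$, and $V$ is decomposable.
\end{proof}

\begin{prop}\label{P:polar}
In Proposition~\ref{P:decompose}, let $\omega$ be one of the forms
$\omega_\alpha$ or $\omega_\alpha-\omega_\beta$. Then $\gb(\omega)=\hbar^{-1}R$
for a monomial $\hbar$ in $x_1,\dots,x_m$ with $\divis\hbar\in\cS$.
\end{prop}
\begin{proof}
We prove the same for $\gb_i=R+\omega(G_i)$, by induction on $i$. Suppose that
$\gb_{i-1}=\hbar_0^{-1}R$. The connection $N$ has a summand
$N'=E(\omega)\otimes V'$ with $V'$ nonzero and $G$-bounded. Let $\hbar$ be the
monomial given by Lemma~\ref{L:slope} for $N'$. A $G$-stable lattice in $V'$
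defines a norm for which $\delta_i$ has operator norm at most $C$. So
\[
\lambda_v(N')=\max\{C,|\omega(\delta_i)|\}
\]
for the valuations in that lemma. Thus $\hbar\,\omega(\delta_i)\in R$, and
$\hbar\,\omega(\delta_i)\notin\gp$ if $\hbar\neq1$.

If $\hbar$ divides $\hbar_0$, then $\gb_i=\gb_{i-1}$. Otherwise $\hbar_0$
divides $\hbar$ and $\hbar\neq1$. Then $\hbar\gb_i$ is an ideal of $R$ that is
not contained in $\gp$. It is $G_{i-1}$-stable, because for $\theta\in G_{i-1}$
we have
\[
\theta\,\omega(\delta_i)=\delta_i\,\omega(\theta)+\omega([\theta,\delta_i])
\in\hbar_0^{-1}R+\gb_i=\gb_i .
\]
By the maximality of $\gp$, it is the unit ideal.
\end{proof}

\section{Good formal structures after modification}\label{S:global}

We now prove Theorem~\ref{T:main}. Call a modification $f:Y\to X_0$
\emph{adapted} if $Y$ is regular and carries a strict normal crossings divisor
$W'$, such that $(Y,\{W'\})$ is a model and the preimage $W$ of $Z$ is a union
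of components of $W'$.

Let $(Y,\Sigma)$ be a model in which the preimage of $Z$ is the support of a
member of $\Sigma$. Apply Lemma~\ref{L:temkin} to the ideal of a divisor
$\sum_{D\in\Sigma}D$, or to its product with other nonzero $\cG$-stable ideals.
The result is adapted, and the flag simply pulls back. Indeed, the pullback of
$\cG$ preserves the new structure sheaf and the new boundary, so the pullback
of $\Omega$ already contains the new generators.

\subsection{Meeting the criterion}

\begin{prop}\label{P:prepare}
There are an adapted modification $Y$ and an integer $h$ such that
Hypothesis~\ref{H:local} holds at every $y\in Y$. Here $R$ is a ramified
completion of order $h$ along $W$, the remaining parameters $x_l$ define the
other components of $W'$, and $G=\cG\otimes R$, $M=f^*\cE\otimes S$.
\end{prop}
\begin{proof}
If $n=0$, it suffices to resolve $(X,Z)$, so assume $n>0$. By
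Proposition~\ref{P:model} with $i=0$, there is a model $Y_0$ on which the ideal
of $Z$ defines a member of $\Sigma$. We construct models $Y_1,\dots,Y_n$ in
turn.

Cover $Y_{i-1}$ by finitely many affine open sets $U$, each with a section
$\delta_U$ of $\cG_i$ that generates $\cG_i/\cG_{i-1}$. For each $U$, choose a
cyclic vector for $\delta_U$ on the generic fibre of $\End(\cE\oplus\cO)$.
Write its relation as $\sum a_j\delta_U^j\be=0$ with $a_j\in\cO(U)$. For each
nonzero $a_j$, take the $\cG_{i-1}$-stable ideal that it generates on $U$. The
largest extension of this ideal to $Y_{i-1}$ is again $\cG_{i-1}$-stable. Apply
Proposition~\ref{P:model}, with index $i-1$, to each of these finitely many
ideals in succession. Call the result $Y_i$.

In this round $\cG_{i-1}$ is unchanged. Over $U$, the new $\cG_i$ is spanned by
$\cG_{i-1}$ and $\sigma\delta_U$, where $\sigma$ is a product of equations of
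members of $\Sigma$. The later rounds leave $\cG_i$ unchanged.

Apply Lemma~\ref{L:temkin} to $Y_n$ to obtain an adapted modification. At a
point over $U$, we may take $\sigma$ to be a monomial in the equations of $W'$.
Put $\delta_i=\sigma\delta_U$. The $\cG_{i-1}$-stable ideal generated by $a_j$
is generated by a monomial $\mu_j$. Since $(\mu_j)$ is stable, $a_j/\mu_j$ lies
in no proper $\cG_{i-1}$-stable ideal. This is Hypothesis~\ref{H:local}(a).

The formula in Hypothesis~\ref{H:local}(b) defines finitely many $\QQ$-divisors
on the preimages of the sets $U$. Extend them to $\QQ$-divisors supported on
$W'$, include $0$, and let $h$ be a common denominator. For each pair
$\Lambda,\Lambda'$ of these divisors and for large $c$, the ideal
\[
\cO(-h\Lambda-cW')+\cO(-h\Lambda'-cW')
\]
is $\cG$-stable. Make all these ideals invertible by Lemma~\ref{L:temkin}. Then
the divisors are totally ordered near each point, and condition (a) still
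holds. Adjoining $h$-th roots along $W$ gives (b).
\end{proof}

By Propositions~\ref{P:decompose} and \ref{P:polar}, at each point of $Y$ we
now have a decomposition $M=\bigoplus M_\alpha$, with
$M_\alpha=E(\omega_\alpha)\otimes V_\alpha$, that satisfies
Definition~\ref{D:good}(b) for $\cG$. The $V_\alpha$ have $\cG$-stable
lattices. It remains to make these free, and to pass from $\cG$ to $\cD_Y$.

\subsection{Free lattices}

Merge the summands for which $\omega_\alpha-\omega_\beta$ takes values in $R$.
Call a lattice of $M$ \emph{split} if it has the form $\bigoplus L_\alpha$,
where $L_\alpha\subset M_\alpha$ is stable under $\theta-\omega_\alpha(\theta)$
for all $\theta\in\cG$. Split lattices exist by the above.

If $R$ is a discrete valuation ring, this notion does not depend on the
decomposition. Indeed, suppose that $(\omega-\omega')(\theta)\notin R$, and let
$V,V'$ be bounded. Then $\theta$ acts injectively on
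$\Hom(E(\omega')\otimes V',E(\omega)\otimes V)$, since the scalar term
dominates. So the merged summands are unique, and so are their forms modulo
forms with values in $R$.

\begin{prop}\label{P:free}
After passing to a further adapted modification, the $V_\alpha$ have free
$\cG$-stable lattices at every point.
\end{prop}
\begin{proof}
Let $\pi:\mathcal Y\to Y$ be the stack of $h$-th roots of the components of
$W$. At the generic point of each component, choose a split lattice over a
Galois ramified completion of order $h$. Replace it by the sum of its Galois
conjugates, which is split by the uniqueness just noted. These lattices descend
to $\mathcal Y$. Together with $f^*\cE$, they determine a reflexive sheaf $\cF$
on $\mathcal Y$.

We claim that $L=\cF\otimes R$ is split at every point $y$. As $L$ is
reflexive, an operator on $M$ preserves $L$ if it does so at each prime
$(x_l)$, $l\leq m$. At such a prime, the merged decomposition is obtained by
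grouping the $M_\alpha$ whose forms have no relative pole along $x_l$. By
construction and uniqueness, $L$ is split there for this coarser decomposition.

Let $A$ be a set of indices such that the projector onto
$M_A=\bigoplus_{\alpha\in A}M_\alpha$ preserves $L$; we begin with the set of
all indices. Put $L_A=L\cap M_A$ and fix $\alpha\in A$. If $A=\{\alpha\}$, then
$\theta-\omega_\alpha(\theta)$ preserves $L_A$ at each $(x_l)$, and hence
preserves $L_A$.

Otherwise, let $\hbar^{-1}R$ be the largest of the ideals
$\gb(\omega_\beta-\omega_\alpha)$ for $\beta\in A$. Then $\hbar\neq1$. Choose
$\theta\in\cG$ such that the elements
$c_\beta=\hbar(\omega_\beta-\omega_\alpha)(\theta)$ of $R$ include a unit. On
$M_\beta$, the operator $T=\hbar(\theta-\omega_\alpha(\theta))$ equals
$\hbar(\theta-\omega_\beta(\theta))+c_\beta$. So $T$ preserves $L_A$ at each
$(x_l)$, and hence preserves $L_A$. It also preserves any split lattice, and it
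acts on the $\beta$-th summand of that lattice as $c_\beta$ modulo $\gm$.

Apply Lemma~\ref{L:split} to the inclusion of $L_A$ into a split lattice of
$M_A$. It shows that $L_A$ decomposes according to whether $c_\beta$ is a unit.
Since $c_\alpha=0$, this partitions $A$ nontrivially. The claim follows by
induction on the size of $A$.

Let $\rho$ be the rank of $\cE$ and put $\gf=\Fitt_\rho(\cF)$. The operators
$\bigoplus_\alpha(\theta-\omega_\alpha(\theta))$ act on $L$, so $\gf$ is
$\cG$-stable. Hence so is the ideal $\pi_*(\gf^h)$ on $Y$. Make it invertible
by an adapted modification $Y'\to Y$ with the pulled back flag.

Let $y'\in Y'$ lie over $y$. The ring $R$ maps to a suitable ramified
completion $R'$ at $y'$. Let $u$ generate $\pi_*(\gf^h)R'$. The ideal $\gf$ is
generated by eigenvectors for the stabilizers, and their $h$-th powers lie in
$uR'$. Since $R'$ is normal, it follows that $\gf^hR'=uR'$. So $\gf R'$ is
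invertible, and $L\otimes R'$ is free modulo torsion. Its summands give the
required free lattices. The polar ideals pull back to monomial ideals, which
are still totally ordered.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Take $Y$ as in Proposition~\ref{P:free}. At a point $y$, let $g$ be the product
of the equations of the components of $W'$ that do not lie in $W$. Then
\[
g\cD_Y\subseteq\cG\subseteq\cD_Y ,
\]
and $S\cap g^{-1}R=R$. The projectors onto the $M_\alpha$ commute with $\cG$,
and hence with $\cD_Y$.

Let $L_\alpha$ be a free $\cG$-stable lattice in $V_\alpha$, of rank
$\rho_\alpha$, regarded as a lattice in $M_\alpha$. Replace $\omega_\alpha$ by
$1/\rho_\alpha$ times the connection form of a generator of $\det L_\alpha$.
This is a closed form on all of $\cD_Y$ with values in $S$. On $\cG$ it differs
from the old $\omega_\alpha$ by a form with values in $R$.

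For $\delta\in\cD_Y$, the operator $\delta-\omega_\alpha(\delta)$ maps
$L_\alpha$ into $M_\alpha\cap g^{-1}L_\alpha=L_\alpha$. This is
Definition~\ref{D:good}(a). Let $\omega$ be one of the $\omega_\alpha$ or a
difference of two of them, with polar ideal $\hbar^{-1}R$ for $\cG$. Then
$\hbar\,\omega(\delta)\in S\cap g^{-1}R=R$. So the polar ideals are the same
for $\cD_Y$ as for $\cG$, which gives (b).
\end{proof}

\begin{cor}\label{C:smooth}
Suppose that $\cD$ is locally free, and that $\cD^\vee$ is locally generated by
forms $dg/g$ with $g\in\cO_X$ invertible outside $Z$. Then
Theorem~\ref{T:main} holds with $\cD_Y$ equal to the sheaf of all elements of
$F$ that preserve $\cO_Y$ and the ideal of $W$.

In particular, let $X\to X'$ be a smooth morphism, with $X$ as in
Hypothesis~\ref{H:main}. Then every flat meromorphic connection relative to
$X'$ acquires good formal structures on a modification of $X$, with respect to
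all relative logarithmic derivations.
\end{cor}
\begin{proof}
A derivation in $F$ that is logarithmic along $W$ takes a regular value on each
such form $dg/g$. So it lies in $\cD\cO_Y$. For a smooth morphism, the dual of
the relative tangent sheaf is generated by the differentials of units.
\end{proof}

In this corollary $Z$ may contain entire fibres of $X\to X'$. So it includes
singular perturbation problems in any number of variables and parameters, with
algebraic coefficients or with convergent or formal power series coefficients.

\begin{remark}\label{R:recover}
Suppose that $(X,\cD)$ is nondegenerate in the sense of \cite{K2}. Its local
rings have no stable ideals other than $0$ and the unit ideal
\cite[Lemma~3.2.5]{K2}. Applying this to the Fitting ideals of $\cD$, and of
the quotient of $\cD^\vee$ by the differentials of functions, shows that
Corollary~\ref{C:smooth} applies. By \cite[Lemma~3.2.4]{K2}, the sheaf $\cD_Y$
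then contains the usual logarithmic partial derivatives at each point. By the
formal Poincar\'e lemma, each $\omega_\alpha$ agrees on these with some
$d\phi_\alpha$, up to a logarithmic form. So Theorem~\ref{T:main} gives an
admissible decomposition in the sense of \cite[Definition~3.4.6]{K2} at every
point of $Y$.

The definition of goodness in \cite{K2} asks slightly more than
Definition~\ref{D:good}: the functions $\phi_\alpha$ and
$\phi_\alpha-\phi_\beta$, and not only their differentials, must be monomial.
A further blowup of these functions achieves this, by the implication
(c)$\Rightarrow$(a) of \cite[Proposition~7.1.3]{K2} and the compactness
argument of \cite[\S8.1]{K2}. Thus \cite[Theorem~8.1.3]{K2} follows from
Theorem~\ref{T:main}, without the analysis in \cite[\S6, \S\S7.2--7.4]{K2}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABTW}
D. Abramovich, A. Belotto da Silva, M. Temkin, and J. W{\l}odarczyk,
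Principalization on logarithmically foliated orbifolds,
arXiv:2503.00926 (2025).

\bibitem{ATW}
D. Abramovich, M. Temkin, and J. W{\l}odarczyk, Functorial embedded resolution
via weighted blowings up, \textit{Algebra Number Theory} \textbf{18} (2024).

\bibitem{AV}
D. Abramovich and A. Vistoli, Compactifying the space of stable maps,
\textit{J. Amer. Math. Soc.} \textbf{15} (2002).

\bibitem{alper}
J. Alper, Good moduli spaces for Artin stacks,
\textit{Ann. Inst. Fourier} \textbf{63} (2013).

\bibitem{andre}
Y. Andr\'e, Structure des connexions m\'eromorphes formelles de plusieurs
variables et semi-continuit\'e de l'irr\'egularit\'e,
\textit{Invent. Math.} \textbf{170} (2007).

\bibitem{Bel}
A. Belotto da Silva, Global resolution of singularities subordinated to a
$1$-dimensional foliation, \textit{J. Algebra} \textbf{447} (2016).

\bibitem{GL}
R. G\'erard and A.H.M. Levelt, Invariants mesurant l'irr\'egularit\'e en un
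point singulier des syst\`emes d'\'equations diff\'erentielles lin\'eaires,
\textit{Ann. Inst. Fourier} \textbf{23} (1973).

\bibitem{IS}
M. Iwano and Y. Sibuya, Reduction of the order of a linear ordinary
differential equation containing a small parameter,
\textit{K\=odai Math. Sem. Rep.} \textbf{15} (1963).

\bibitem{JM}
M. Jonsson and M. Musta\c{t}\u{a}, Valuations and asymptotic invariants for
sequences of ideals, \textit{Ann. Inst. Fourier} \textbf{62} (2012).

\bibitem{K1}
K.S. Kedlaya, Good formal structures for flat meromorphic connections, I:
Surfaces, \textit{Duke Math. J.} \textbf{154} (2010).

\bibitem{K2}
K.S. Kedlaya, Good formal structures for flat meromorphic connections, II:
Excellent schemes, \textit{J. Amer. Math. Soc.} \textbf{24} (2011);
arXiv:1001.0544.

\bibitem{K3}
K.S. Kedlaya, Good formal structures for flat meromorphic connections, III:
Irregularity and turning loci, \textit{Publ. RIMS} \textbf{57} (2021).

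\bibitem{Kbook}
K.S. Kedlaya, \textit{$p$-adic Differential Equations},
Cambridge Univ. Press, 2010.

\bibitem{M1}
T. Mochizuki, Good formal structure for meromorphic flat connections on smooth
projective surfaces, \textit{Adv. Stud. Pure Math.} \textbf{54} (2009).

\bibitem{M2}
T. Mochizuki, Wild harmonic bundles and wild pure twistor $D$-modules,
\textit{Ast\'erisque} \textbf{340} (2011).

\bibitem{M3}
T. Mochizuki, Algebraic integrable connections with bounded irregularity,
arXiv:2603.02750 (2026).

\bibitem{sabbah}
C. Sabbah, \'Equations diff\'erentielles \`a points singuliers irr\'eguliers et
ph\'enom\`ene de Stokes en dimension 2, \textit{Ast\'erisque} \textbf{263}
(2000).

\bibitem{T}
M. Temkin, Functorial desingularization over $\QQ$: boundaries and the embedded
case, \textit{Israel J. Math.} \textbf{224} (2018).

\bibitem{W}
J. W{\l}odarczyk, Functorial resolution by torus actions,
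arXiv:2203.03090 (2022).

\end{thebibliography}
\end{document}
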